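\documentclass[12pt,oneside]{amsbook}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\swapnumbers
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[chapter]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\esup}{\operatorname*{ess\,sup}}
\begin{document}

\begin{center}
{\Large Global Solutions and Cosmic No-Hair\\[4pt]
for the $T^2$-Symmetric Einstein--Euler Equations}\\[10pt]
Claude. Autonomous unpublished manuscript
\end{center}

\section*{Abstract}
We prove a cosmic no-hair theorem for the Einstein--Euler equations with
positive cosmological constant and $T^2$ symmetry. The fluid satisfies
$p=a^2\rho$ with $0<a<1$ and moves orthogonally to the symmetry orbits.
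Shock waves, gravitational waves of both polarizations and an arbitrary
twist are allowed. A Nishida-type analysis of a Glimm scheme gives a
global solution for data of arbitrarily large variation. We then show
that every entropy solution approaches de Sitter space, uniformly and
exponentially, in the causal past of each observer. The twist is
controlled by a weighted estimate along light rays, which applies in
vacuum as well.

\chapter{Introduction}

\section{The Cosmic No-Hair Conjecture}

In 1917 Einstein added a constant $\Lambda>0$ to his field equations, and
de Sitter found a vacuum solution of the new equations. Its expanding
part is
\begin{equation}\label{dS}
 g_{dS}=-H^{-2}dt^2+e^{2t}\big(dx^2+(dy^1)^2+(dy^2)^2\big),
 \qquad H=\sqrt{\Lambda/3}.
\end{equation}
The cosmic no-hair conjecture, which goes back to Gibbons and Hawking
\cite{GH}, predicts that a generic expanding universe with $\Lambda>0$
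eventually looks like \eqref{dS} to each observer, however irregular it
was at first.

Wald proved this for a large class of homogeneous models \cite{Wald}.
Near de Sitter space it follows from the stability theorem of Friedrich
\cite{Fr}. For small perturbations of a homogeneous fluid with
$p=a^2\rho$ and $a^2\le1/3$ it follows from \cite{RS,Sp,LV}. When
$a^2>1/3$, formal and numerical work indicates that the fluid itself is
unstable \cite{Re,BMO}.

For large inhomogeneous data, the work closest to ours is that of
Andr\'easson and Ringstr\"om \cite{AR}. They proved the conjecture for
smooth solutions of the Einstein--Vlasov system with Gowdy symmetry,
which is $T^2$ symmetry with vanishing twist. With twist, their theorem
assumes an asymptotic lower bound on the lapse, called
$\lambda$-asymptotics. Creminelli, Hershkovits, Senatore and Vasy
\cite{CHSV} used mean curvature flow to prove a no-hair theorem for a
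wide class of spacetimes with two-dimensional symmetry orbits. There the
existence of a smooth spacetime is a hypothesis, and the convergence is
in a weaker, averaged sense.

A fluid with large data does not stay smooth, so the conjecture must be
posed for solutions with shock waves. Such solutions of the Einstein
equations were constructed locally by Groah and Temple \cite{GT} and by
Barnes, LeFloch, Schmidt and Stewart \cite{BLSS}. For $\Lambda=0$, global
foliations were obtained in Gowdy symmetry by LeFloch and Rendall
\cite{LR}, and a finite-energy theory was developed by Le Floch and
LeFloch \cite{LL1,LL2}. These works do not address the no-hair question.

\section{The Einstein--Euler Equations}

We study
\[
 \mathrm{Ric}-\tfrac12Rg+\Lambda g=T,\qquad
 T=(\rho+p)\,u\otimes u+p\,g,\qquad p=a^2\rho,
\]
on $[0,\infty)\times S^1\times T^2$. The time $t$ is chosen so that the
area of the orbits is proportional to $e^{2t}$. With
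$\zeta^j=dy^j+G^j\,dx$, the metric is
\begin{equation}\label{metric}
 g=-N^2dt^2+B^2dx^2
 +e^{2t}\big(e^{P}(\zeta^1+Q\zeta^2)^2+e^{-P}(\zeta^2)^2\big).
\end{equation}
All coefficients depend on $(t,x)$ only. The fluid moves orthogonally to
the orbits, with rapidity $\varphi$ and velocity $v=\tanh\varphi$
relative to the slices. The mixed Einstein equations then say that the
two twist quantities are constant. After a linear change of $(y^1,y^2)$
they read
\begin{equation}\label{twist}
 G^1_t+QG^2_t=0,\qquad G^2_t=KNBe^{P-4t},
\end{equation}
where $K\in\mathbb R$. Gowdy symmetry is the case $K=0$.

We use the following notation. For the geometry,
\begin{gather*}
 c=N/B,\qquad D_\pm=\partial_t\pm c\,\partial_x,\qquad
 A_\pm=\tfrac12\big(D_\pm P+ie^PD_\pm Q\big),\\
 W=\tfrac12(|A_+|^2+|A_-|^2),\qquad J=\tfrac12(|A_+|^2-|A_-|^2),\\
 \omega=\Lambda N^2,\qquad \chi=\frac{K^2}{4\Lambda}e^{P-6t},\qquad
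 \kappa=\omega\chi,\qquad V=\omega+\kappa .
\end{gather*}
Thus $A_\pm$ are the gravitational waves and $\kappa$ is the energy of
the twist. For the fluid,
\begin{gather*}
 \mu=N^2\rho,\qquad k=\frac{a}{1+a^2}<\frac12,\qquad \theta=k\ln\mu,\\
 E=\mu(\cosh^2\varphi+a^2\sinh^2\varphi),\qquad
 \Pi=\mu(\sinh^2\varphi+a^2\cosh^2\varphi),\\
 F=(1+a^2)\mu\sinh\varphi\cosh\varphi,\qquad
 m=\tfrac12(E-\Pi)=\tfrac12(1-a^2)\mu .
\end{gather*}
Note that
\begin{equation}\label{signs}
 m\ge0,\qquad \Pi\ge0,\qquad \Pi\pm F\ge-m .
\end{equation}

The remaining Einstein equations are those of \cite{BCIM,AR}, whose time
variable is our $e^{2t}$. In the present variables they are
\begin{gather}
 \partial_t\ln\omega=3+W+\Pi-V,\qquad \partial_t\ln c=2-V-m,\label{odes}\\
 c\,\partial_x\ln\omega=J-F,\label{mom}\\
 \partial_t(A_\pm/c)\mp\partial_xA_\pm
 =-\big(A_++A_-+\kappa+2iA_\pm\Im A_\mp\big)/c,\label{wave}\\
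 \partial_t(B_t/N)-\partial_x(N_x/B)
 =\big(1-\Re(A_+\overline{A_-})-m-a^2\mu-3\kappa\big)/c.\label{last}
\end{gather}
By \eqref{odes},
\begin{equation}\label{h}
 h:=\partial_t\ln B=\tfrac12(W+E+V-1).
\end{equation}
When \eqref{odes} and \eqref{mom} are used to eliminate the derivatives
of $N$ and $B$, the Euler equations become
\begin{equation}\label{euler}
\begin{aligned}
 \partial_t(E/c)+\partial_xF
 &=\big((W-1)m-\tfrac12V(E+\Pi)-2a^2\mu\big)/c,\\
 \partial_t(F/c)+\partial_x\Pi&=-(VF+mJ)/c .
\end{aligned}
\end{equation}
We collect the unknowns in the vector
\[
 w=(\theta,\varphi,A_+,A_-,\ln\omega,\ln c,P).
\]

\begin{definition}
A metric \eqref{metric} and a fluid form an \textbf{entropy solution} if
\begin{enumerate}
\item $w,G^1,G^2$ are bounded and $N,P,Q$ are Lipschitz on bounded time
intervals, and $w$ is continuous in $t$ with values in $L^1(S^1)$;
\item \eqref{twist} and \eqref{odes}--\eqref{euler} hold in the sense of
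distributions;
\item the entropy inequality \eqref{entropy} below holds for every smooth
convex entropy.
\end{enumerate}
A \textbf{vacuum solution} is defined in the same way, with $\mu\equiv0$
and the fluid variables omitted.
\end{definition}

Initial data consist of $K$ and the values of $w,Q,G^1,G^2$ at $t=0$,
subject to
\begin{equation}\label{constraints}
 cP_x=\Re(A_+-A_-),\qquad ce^PQ_x=\Im(A_+-A_-),\qquad c(\ln\omega)_x=J-F.
\end{equation}
So $\theta,\varphi,A_\pm,c$ may be chosen freely, apart from the three
scalar conditions that make $P,Q,\omega$ periodic.

\section{Statement of Main Theorems}

Throughout, $\Lambda>0$, $0<a<1$ and $K\in\mathbb R$ are arbitrary.

\begin{theorem}\label{T1}
Let the initial data have finite total variation and satisfy
\eqref{constraints}. Then there is an entropy solution with these data,
defined for all $t\ge0$, and $\Var w(t,\cdot)$ is bounded on bounded time
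intervals.
\end{theorem}

Let $\bar g$ and $\mathrm{II}$ denote the metric and second fundamental
form of the slices, and put
\[
 \nu=\min\Big\{3a,\frac{1+3a}{1+a}\Big\},\qquad \beta=\frac\nu k .
\]
For $a^2\le1/3$ this gives $\beta=3(1+a^2)$, the decay rate of a
homogeneous fluid at rest. In all cases $\beta>3$, because
$(1+a^2)(1+3a)-3a(1+a)=1-2a^2+3a^3>0$.

\begin{theorem}\label{T2}
For every entropy solution and every vacuum solution on $t\ge0$ there is
a constant $C$ such that, almost everywhere,
\begin{equation}\label{rates}
 |\Lambda N^2-3|\le Ce^{-2t},\quad |A_\pm|\le Ce^{-t},\quad
 \kappa\le Ce^{-6t},\quad \rho\cosh^2\varphi\le Ce^{-\beta t}.
\end{equation}
Moreover:
\begin{enumerate}
\item $|\mathrm{II}-H\bar g|_{\bar g}\le Ce^{-t}$, and $e^{-2t}\bar g$
converges uniformly to a bounded, uniformly positive metric on
$S^1\times T^2$.
\item For each future inextendible causal curve there are bi-Lipschitz
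spatial coordinates, independent of $t$, that cover its causal past at
late times. In them $g=g_{dS}+O(e^{-t})$ on that set, the error being
measured in an orthonormal frame of \eqref{dS}.
\item If $g$ is $C^2$, it is future causally geodesically complete.
\end{enumerate}
\end{theorem}

For radiation we can also describe what is left of the fluid.

\begin{theorem}\label{T3}
If $a^2=1/3$, the solution in Theorem \ref{T1} can be chosen so that the
variations of $\ln\rho$ and $\varphi$ are bounded uniformly for $t\ge0$.
As $t\to\infty$, $\ln(e^{4t}\rho)$ and $\varphi$ converge in $L^1(S^1)$
to functions of bounded variation.
\end{theorem}

Theorem \ref{T2} goes beyond \cite{AR} in two ways. It covers a fluid
with shock waves, including the range $a^2>1/3$, and it makes no
hypothesis on the twist or on the late-time behavior of the lapse. The
first estimate in \eqref{rates} implies $\lambda$-asymptotics, which to
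our knowledge had not been established for $K\ne0$ even for smooth vacuum
solutions. We do not prove uniqueness, and we do not treat a fluid
velocity tangent to the orbits. Our convergence is at the level of the
metric and its connection, since the curvature is discontinuous at a
shock.

The construction rests on the method of Nishida \cite{Ni}, in the
relativistic form due to Smoller and Temple \cite{ST}. For $p=a^2\rho$
the shock curves are translates of one another in the plane of Riemann
invariants, and this yields a variation estimate for waves of any size.
Wissman \cite{Wi} carried this estimate over to a larger system. He first
solves the Riemann problem for $(\rho,v)$ and then attaches a further
field, the entropy, that does not affect it. We attach the gravitational
field in the same manner. It acts back on the fluid through source terms,
and translation invariance keeps their effect linear in the variation
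without a lower bound on the density. Source terms were combined with
Nishida's estimate in related ways in \cite{PRV,GT}.

The main difficulty in Theorem \ref{T2} is the twist. If $K=0$, then
\eqref{odes} gives $\liminf\omega\ge3$ at once, and this damps the
gravitational waves. If $K\ne0$, the same argument needs $\chi\to0$. That
requires a bound on the waves, whose damping in turn depends on $\omega$.
We break this circle by estimating the products
\[
 |A_\pm+1|^2\big(\omega^{-1}+b(t)\chi\big)
\]
along light rays, with a slowly increasing weight $b$. The second factor
supplies a term that is negative and quadratic in the opposing wave, so
no prior bound on that wave is needed.

Chapter \ref{ch2} describes the waves of the system and proves the
interaction estimate. Chapter \ref{ch3} sets up the Glimm scheme, and
Chapter \ref{ch4} proves Theorem \ref{T1}. Chapter \ref{ch5} proves
Theorems \ref{T2} and \ref{T3}.

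\chapter{Self-Gravitating Gas Dynamics}\label{ch2}

\section{Riemann Invariants}

The principal part of \eqref{euler} is the flat system
\begin{equation}\label{flat}
 E_t+F_x=0,\qquad F_t+\Pi_x=0
\end{equation}
on the convex cone $|F|<E$. Its Riemann invariants are
$\theta\pm\varphi$. They travel with speeds $\pm\lambda_\pm$, where
\[
 \lambda_\pm=\frac{a\pm v}{1\pm av}.
\]

\begin{proposition}\label{sources}
For smooth solutions of \eqref{odes}, the system \eqref{euler} is
equivalent to
$(\partial_t\pm c\lambda_\pm\partial_x)(\theta\pm\varphi)=S_\pm$, where
\begin{equation}\label{S}
 S_\pm=\frac{2k-\lambda_\pm}2W\mp\frac{1-2k\lambda_\pm}2J
 -\frac{\lambda_\pm+2k}2(V-3)-\frac{3a\pm v}{1\pm av}-km .
\end{equation}
Furthermore,
\begin{equation}\label{Sbound}
 S_\pm\le\tfrac12\max\{|A_+|^2,|A_-|^2\}+(3-V)_+-\nu
 \qquad\text{if }\pm\varphi\ge0 .
\end{equation}
\end{proposition}

\begin{proof}
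Put $\Theta=\frac12(S_++S_-)$ and $\Phi=\frac12(S_+-S_-)$. We have
\[
 dE=k^{-1}E\,d\theta+2F\,d\varphi,\qquad
 dF=k^{-1}F\,d\theta+(E+\Pi)\,d\varphi,
\]
and
\[
 \lambda_++\lambda_-=\frac{2a(1-v^2)}{1-a^2v^2},\qquad
 \lambda_+-\lambda_-=\frac{2v(1-a^2)}{1-a^2v^2}.
\]
Substituting $(\Theta,\Phi)$ for $(d\theta,d\varphi)$ and collecting the
terms in $W$, $J$ and $V$ gives
\begin{align*}
 k^{-1}E\Theta+2F\Phi&=(2-V-m)E+(W-1)m-\tfrac12V(E+\Pi)-2a^2\mu,\\
 k^{-1}F\Theta+(E+\Pi)\Phi&=(2-V-m)F-VF-mJ .
\end{align*}
By \eqref{odes} and \eqref{euler}, the right sides equal $E_t+cF_x$ and
$F_t+c\Pi_x$. This proves the first claim.

If $\pm v\ge0$, then $a\le\lambda_\pm<1$. The first two terms of
\eqref{S} are then at most $\frac12(W+|J|)=\frac12\max|A_\pm|^2$, and the
third is at most $(3-V)_+$. Finally, $(3a+s)/(1+as)$ is monotone on
$0\le s\le1$, so its minimum there is $\nu$.
\end{proof}

For a smooth convex entropy $\eta(E,F)$ of \eqref{flat} with flux $q$,
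the entropy inequality is
\begin{equation}\label{entropy}
 \partial_t(\eta/c)+\partial_xq\le
 \big(\eta_\theta\Theta+\eta_\varphi\Phi-(2-V-m)\eta\big)/c .
\end{equation}
Smooth solutions satisfy it with equality.

\section{Jump Conditions}

We write $\Delta$ for the right value minus the left value. Define
$\Gamma$ on $[0,\infty)$ and $\psi$ on $\mathbb R$ by
\[
 \sinh\Gamma(\sigma)=2k\sinh\frac{\sigma}{2k},\qquad
 \psi(\varepsilon)=\begin{cases}\varepsilon,&\varepsilon\ge0,\\
 -\Gamma(-\varepsilon),&\varepsilon<0.\end{cases}
\]
Then $\Gamma'^2=(1+s^2)/(1+4k^2s^2)$ with $s=\sinh(\sigma/2k)$. Hence
$\Gamma$ is convex and $1\le\Gamma'<1/2k$.

\begin{lemma}[Smoller and Temple \cite{ST}; see also \cite{Wi}]\label{curves}
The states that can be joined on the right of a given state by an
$i$-wave of \eqref{flat}, $i=1,2$, are given by
\[
 \Delta\theta=(-1)^i\varepsilon,\qquad
 \Delta\varphi=\psi(\varepsilon),\qquad \varepsilon\in\mathbb R .
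\]
The wave is a rarefaction for $\varepsilon>0$ and a Lax shock for
$\varepsilon<0$. All wave speeds lie in $(-1,1)$, and the shock speed is
monotone along each shock curve.
\end{lemma}

The formula for $\Gamma$ restates the usual jump relation
\[
 \tanh^2\Delta\varphi
 =\frac{a^2(\mu_R-\mu_L)^2}{(\mu_L+a^2\mu_R)(\mu_R+a^2\mu_L)} .
\]
What matters is that the curves do not depend on the base state. Since
the shock speed is monotone, shocks of any strength dissipate every
convex entropy \cite{Lax}.

\section{The Riemann Problem}

As $\psi$ is an increasing bijection of $\mathbb R$, the equations
\begin{equation}\label{RP}
 \Delta\theta=\varepsilon_2-\varepsilon_1,\qquad
 \Delta\varphi=\psi(\varepsilon_1)+\psi(\varepsilon_2)
\end{equation}
have exactly one solution. This solves every Riemann problem for
\eqref{flat}.

\begin{lemma}\label{region}
If both states of a Riemann problem satisfy $\theta+|\varphi|\le S$, then
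so does the solution.
\end{lemma}

\begin{proof}
Because $\Gamma(\sigma)\ge\sigma$, the value of $\theta+\varphi$ in the
middle state is at most its value in the left state. Likewise
$\theta-\varphi$ in the middle state is at most its value in the right
state. Both invariants are monotone across a rarefaction.
\end{proof}

We now attach the gravitational field. Put
\[
 \mathcal U(w)=\Big(\frac Ec,\frac Fc,\frac{A_+}c,\frac{A_-}c,
 \ln\omega,\frac1c,P\Big),\qquad
 \mathcal F(w)=(F,\Pi,-A_+,A_-,0,0,0).
\]
Equations \eqref{odes}, \eqref{wave}, \eqref{euler} and the identity
$P_t=\Re(A_++A_-)$ form the balance law
\begin{equation}\label{system}
 \partial_t\mathcal U(w)+\partial_x\mathcal F(w)
 =D\mathcal U(w)\,\mathcal R(t,w).
\end{equation}
The associated ordinary differential equation $\dot w=\mathcal R(t,w)$ is
\begin{equation}\label{ODE}
\begin{gathered}
 \dot\theta\pm\dot\varphi=S_\pm,\qquad
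 \dot A_\pm=(1-V-m)A_\pm-A_\mp-\kappa-2iA_\pm\Im A_\mp,\\
 \dot\omega/\omega=3+W+\Pi-V,\qquad \dot c/c=2-V-m,\qquad
 \dot P=\Re(A_++A_-).
\end{gathered}
\end{equation}

Consider the Riemann problem for \eqref{system} with zero right side. Let
$\omega,c,P$ keep their initial jumps at $x=0$, and set $X=x/c_L$ for
$x<0$ and $X=x/c_R$ for $x>0$. In the variables $(t,X)$ the fluid solves
\eqref{flat}, and $A_\pm$ is transported with speed $\mp1$. So the
problem is solvable for any two states, with speeds at most
$\max\{c_L,c_R\}$. The solution satisfies
$\partial_t(\eta/c)+\partial_xq\le0$ for every convex entropy.

\section{Interaction Estimates}

With $\varepsilon_1,\varepsilon_2$ as in \eqref{RP}, let
$d_0(\Delta\theta,\Delta\varphi)=|\varepsilon_1|+|\varepsilon_2|$. The
next proposition is Nishida's estimate, in a form that suits source
terms. We include a short proof.

\begin{proposition}\label{triangle}
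For $z,z'\in\mathbb R^2$, with $|\cdot|_\infty$ the maximum norm,
\[
 2k|z|_\infty\le d_0(z)\le|z|_\infty,\qquad d_0(z+z')\le d_0(z)+d_0(z').
\]
In particular, $d_0$ is $1$-Lipschitz for the maximum norm.
\end{proposition}

\begin{proof}
The lower bound follows from $|\psi(\varepsilon)|\le|\varepsilon|/2k$. If
$\varepsilon_1\varepsilon_2\le0$, then $d_0=|\Delta\theta|$. Otherwise
$d_0\le|\Delta\varphi|$. This gives the upper bound.

Among the waves that resolve $z$ and $z'$, let $\sigma_i$ be the total
strength of the $i$-shocks and $r$ the total strength of the
rarefactions. Let $\varepsilon_1,\varepsilon_2$ resolve
$z+z'=(\Delta\theta,\Delta\varphi)$. We must show that
$|\varepsilon_1|+|\varepsilon_2|\le\sigma_1+\sigma_2+r$.

If $\varepsilon_1\varepsilon_2\le0$, the left side is $|\Delta\theta|$
and the claim is clear. If both are positive, the left side is
$\Delta\varphi\le r$. If both are negative, then the superadditivity of
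$\Gamma$ gives
\[
 \Gamma(|\varepsilon_1|)+\Gamma(|\varepsilon_2|)=-\Delta\varphi
 \le\Gamma(\sigma_1)+\Gamma(\sigma_2).
\]
Also $|\varepsilon_1|-|\varepsilon_2|=\Delta\theta$ differs from
$\sigma_1-\sigma_2$ by at most $r$. If the claim failed, we would have
both $|\varepsilon_1|>\sigma_1$ and $|\varepsilon_2|>\sigma_2$, contrary
to the last display.
\end{proof}

For two states of the full system we set
\[
 d(w_L,w_R)=d_0(\Delta\theta,\Delta\varphi)+|\Delta A_+|+|\Delta A_-|
 +|\Delta\ln\omega|+|\Delta\ln c|+|\Delta P| .
\]
This satisfies the triangle inequality and is comparable to $|w_R-w_L|$
on the whole state space. Any state $w_*$ in the Riemann solution divides
its waves into two groups, so
\begin{equation}\label{additive}
 d(w_L,w_*)+d(w_*,w_R)=d(w_L,w_R).
\end{equation}

\chapter{The Glimm Difference Scheme}\label{ch3}

\section{Glimm Difference Scheme}

We use the scheme of Glimm \cite{Gl} with a fractional step for the
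source, as in \cite{DH}. It is enough to work on a time interval of
length one, which we write as $[0,1]$, starting from any $w(0)$ of finite
variation. The constraints play no role in this chapter.

Divide $S^1$ into an even number of intervals of length $\Delta x$, and
let $\Delta x/\Delta t=2e^2\sup c(0)$. Since $\dot c\le2c$ in
\eqref{ODE}, neighboring Riemann solutions will not meet. Sample the data
to obtain a function that is constant on cells of length $2\Delta x$.
Given such a function at $t_j=j\Delta t$, proceed in three steps.
\begin{enumerate}
\item Solve the Riemann problems at the ends of the cells up to time
$t_{j+1}$.
\item On each cell of the staggered mesh, replace the result by its value
at one point. The relative position of this point is the same in all
cells, and is chosen uniformly and independently for each $j$.
\item Move each new value by the exact flow of \eqref{ODE} from $t_j$ to
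$t_{j+1}$.
\end{enumerate}

For a function $w$ on $S^1$, let $\mathcal V(w)$ be the supremum of
$\sum_id(w(x_i),w(x_{i+1}))$ over cyclically ordered points. It is
comparable to $\Var w$, and sampling does not increase it.

\section{Estimates on Approximate Solutions}

\begin{proposition}\label{box}
There is a constant $L$, independent of the mesh and the sampling, such
that the approximate solutions take values in the convex set
$\mathcal K$ on which $\theta+|\varphi|\le L$ and all other components of
$w$ have modulus at most $L$. On $\mathcal K$ the field $\mathcal R$ is
bounded and Lipschitz.
\end{proposition}

\begin{proof}
Let $\mathcal A(t)=\mathcal A_0e^{3t}$ and
$S(t)=S_0+\int_0^t(\mathcal A^2+3)$, with $\mathcal A_0\ge1$ and $S_0$ so
large that the data satisfy
\begin{equation}\label{firstbox}
 |A_\pm|\le\mathcal A(t),\qquad\theta+|\varphi|\le S(t).
\end{equation}
Steps (1) and (2) preserve these bounds, by Lemma \ref{region}. Consider
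step (3). If $|A_\pm|=\mathcal A\ge|A_\mp|$, then
\[
 \tfrac{d}{dt}|A_\pm|\le(2-V)\mathcal A+\kappa\le2\mathcal A<\mathcal A',
\]
because $\kappa\le V\le V\mathcal A$. If
$\theta\pm\varphi=S\ge\theta\mp\varphi$, then $\pm\varphi\ge0$, and
\eqref{Sbound} gives $S_\pm<S'$. So the flow preserves \eqref{firstbox}.

Since $2k<1$,
\begin{equation}\label{Ebound}
 \mu e^{2|\varphi|}\le e^{(\theta+|\varphi|)/k}.
\end{equation}
Thus $\mu,E,F,\Pi$ and their derivatives in $(\theta,\varphi)$ are
bounded. Steps (1) and (2) create no new values of $P,\omega,c$. From
\eqref{ODE} we therefore bound, in turn, $|P|$, then $\omega$ and $V$
from above, and then $|\ln\omega|$ and $|\ln c|$. The last assertion
follows from \eqref{Ebound} and $1\pm av\ge1-a$.
\end{proof}

The set $\mathcal K$ is unbounded, since it allows arbitrarily small
densities. This does no harm, because the constants in Proposition
\ref{triangle} are global.

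\begin{proposition}\label{BV}
The approximate solutions are bounded and satisfy
\[
 \mathcal V(w(t))\le C\,\mathcal V(w(0)),\qquad
 \|w(t)-w(s)\|_{L^1}\le C(|t-s|+\Delta t),
\]
with $C$ independent of the mesh and the sampling.
\end{proposition}

\begin{proof}
By \eqref{additive} and the triangle inequality, steps (1) and (2) do not
increase $\mathcal V$. Let $w,w'$ be two solutions of \eqref{ODE} in
$\mathcal K$. The quantity $d(w,w')$ is a Lipschitz function of $w'-w$
alone, so
\[
 \tfrac d{dt}\,d(w,w')\le C|\mathcal R(t,w')-\mathcal R(t,w)|
 \le C\,d(w,w').
\]
Hence step (3) multiplies $\mathcal V$ by at most $e^{C\Delta t}$, which
proves the first estimate.

Steps (1) and (2) change $w$ by at most $C\mathcal V\Delta x$ in $L^1$,
and step (3) by at most $C\Delta t$. This proves the second. The mean and
the variation of $w(t)$ are now bounded, and so is $w$.
\end{proof}

\chapter{Existence Theorem}\label{ch4}

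\section{Existence of Weak Solutions}

We use the sampling lemma of Glimm \cite{Gl}; see also
\cite[Chapter 13]{Da}. Suppose that the approximate solutions and their
variations are uniformly bounded. Let $f$ be a smooth function of $w$ and
$\phi$ a test function. The lemma states that
\[
 \sum_j\int\big(f(w\text{ after step (2)})
 -f(w\text{ before step (2)})\big)\,\phi(t_j,x)\,dx
\]
tends to zero in mean square, over the sampling sequences, as
$\Delta x\to0$.

\begin{proposition}\label{weak}
For data $w(0)$ of finite variation, \eqref{system} has a weak solution
on $t\ge0$ that satisfies \eqref{entropy}. On bounded time intervals it
is bounded, has bounded variation in $x$, and is Lipschitz in $t$ with
values in $L^1$.
\end{proposition}

\begin{proof}
Apply the sampling lemma to the components of $\mathcal U$ and to
$\eta/c$, for countable dense families of convex entropies and test
functions. There are a sampling sequence and a subsequence of meshes
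along which all these errors vanish. By Proposition \ref{BV} and Helly's
theorem, a further subsequence converges in $L^1$ for every $t$.

Step (1) solves the homogeneous system exactly and dissipates $\eta/c$.
Step (3) changes $f(w)$ by $\Delta t\,Df(w)\mathcal R+O(\Delta t^2)$. The
limit therefore satisfies \eqref{system} and \eqref{entropy} on $[0,1]$.
Its value at $t=1$ has finite variation, so the construction can be
repeated on each successive unit interval.
\end{proof}

\section{The Constraint Equations}

The coefficient $c$ may be discontinuous in $x$, but light rays are still
well defined.

\begin{lemma}\label{rays}
Let $\ln c$ and $\partial_t\ln c$ be bounded on $[0,T]\times S^1$. Then
$\partial_t$, $D_+$ and $D_-$ have flows that preserve null sets. For
bounded $f$ and $f_1$, the equation
$\partial_t(f/c)\pm\partial_xf=f_1/c$ holds weakly if and only if $f$ is
Lipschitz along almost every integral curve of $D_\pm$, with
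$D_\pm f=f_1+f\,\partial_t\ln c$.
\end{lemma}

\begin{proof}
Lift to $x\in\mathbb R$ and put $X=\int_0^xdx'/c$. The map
$(t,x)\mapsto(t,X)$ is locally bi-Lipschitz. The three vector fields
become $\partial_t+X_t\partial_X$ and $\partial_t+(X_t\pm1)\partial_X$,
and $\partial_XX_t=-\partial_t\ln c$ is bounded. The equation becomes
$\partial_tf+\partial_X((X_t\pm1)f)=f_1$. This is a continuity equation
with Lipschitz velocity, for which the assertions are classical.
\end{proof}

Applied to \eqref{wave}, the lemma gives
\begin{equation}\label{DA}
 D_\mp A_\pm=(1-V-m)A_\pm-A_\mp-\kappa-2iA_\pm\Im A_\mp .
\end{equation}
Applying its converse part to $|A_\pm|^2$, we obtain
\begin{align}
 \partial_t(J/c)-\partial_xW&=-\big((V+m)J+\kappa\Re(A_+-A_-)\big)/c,
 \label{Jeq}\\
 \partial_t(W/c)-\partial_xJ&=-\big((V+m)W+2\Re(A_+\overline{A_-})
 +\kappa P_t\big)/c.\label{Weq}
\end{align}

\begin{proof}[Proof of Theorem \ref{T1}]
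Take the solution of Proposition \ref{weak}. Recover $N$ and $B$ from
$\omega$ and $c$. Define $Q$ by $Q_t=e^{-P}\Im(A_++A_-)$, and $G^1,G^2$
by \eqref{twist}. It remains to verify \eqref{constraints} for $t>0$, and
\eqref{last}.

The difference of the two equations \eqref{wave} is
\[
 \partial_t\frac{A_+-A_-}c-\partial_x(A_++A_-)
 =-\frac{2i}c\big(\Re A_+\Im A_--\Re A_-\Im A_+\big).
\]
Its real part says that $P_x-\Re(A_+-A_-)/c$ is independent of $t$. So
the first constraint holds and $P$ is Lipschitz. Its imaginary part,
multiplied by $e^{-P}$, then says that $Q_x-e^{-P}\Im(A_+-A_-)/c$ is
independent of $t$. This gives the second constraint.

For the third, consider the finite measure
$Y(t)=\partial_x\ln\omega-(J-F)/c$. By \eqref{Jeq} and \eqref{euler},
\[
 \partial_t\frac{J-F}c-\partial_x(W+\Pi)=-V\frac{J-F}c-\kappa P_x .
\]
Also $\partial_xV=(1+\chi)\partial_x\omega+\kappa P_x$. Together with
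\eqref{odes}, these identities give
\[
 \partial_tY=-(1+\chi)\Big(\partial_x\omega-\omega\frac{J-F}c\Big)
 =-(1+\chi)\,\widehat\omega\,Y .
\]
Here the chain rule for functions of bounded variation gives
$\partial_x\omega=\widehat\omega\,\partial_x\ln\omega$, with
$\widehat\omega$ bounded and equal to $\omega$ away from the jumps. Since
$Y(0)=0$, Gronwall's inequality for the total mass of $Y$ gives $Y=0$. In
particular, $N$ is Lipschitz.

Finally, $B_t/N=h/c$ and $N_x/B=\frac12(J-F)$. From \eqref{odes},
\[
 \partial_t\frac{V-1}c
 =\big(V(1+W+\Pi+m)+\kappa(P_t-6)+2-V-m\big)/c .
\]
Adding this to \eqref{Weq} and to the first equation of \eqref{euler}
gives twice \eqref{last}.
\end{proof}

\chapter{Asymptotic Estimates}\label{ch5}

In the first three sections of this chapter we fix an arbitrary entropy
solution or vacuum solution. Inequalities hold almost everywhere, and
constants may depend on the solution. By \eqref{odes} and \eqref{mom},
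\begin{equation}\label{Domega}
 D_\pm\ln\omega=3+|A_\pm|^2+\Pi\mp F-V,\qquad
 D_\pm\chi=(2\Re A_\pm-6)\chi .
\end{equation}

We use the following comparison principle.

\begin{lemma}\label{barrier}
On a compact time interval, let $(t,w)$ take its values in a compact set
$\Omega$. Let $\Psi_1,\dots,\Psi_l$ be continuous functions on $\Omega$.
Suppose that each $\Psi_j(t,w)$ is Lipschitz along almost every integral
curve of one of $\partial_t,D_+,D_-$, with derivative $\Psi_j'(t,w)$,
where $\Psi_j'$ is continuous on $\Omega$. Assume that $\Psi_j'<0$ at
each point of $\Omega$ where $\Psi_j=0$ and all $\Psi_i\le0$. If all
$\Psi_j\le0$ initially, then they remain so.
\end{lemma}

\begin{proof}
By compactness there is $\delta>0$ such that $\Psi_j'<0$ wherever
$\Psi_j\ge0$ and all $\Psi_i\le\delta$. Let $C$ bound the $|\Psi_j'|$. If
the conclusion holds at $t_0$, then all $\Psi_i\le\delta$ up to time
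$t_0+\delta/C$. During that time no $\Psi_j$ can become positive along
its curves. Finitely many such steps cover the interval.
\end{proof}

\section{The Twist}

Put $Z_\pm=A_\pm+1$. This shift corresponds to the variables of
\cite{BCIM}, and it removes the twist from the source of \eqref{DA}:
\[
 D_\mp Z_\pm=(1-V-m)Z_\pm-\overline{Z_\mp}+\omega+m-2iZ_\pm\Im Z_\mp .
\]
Consequently,
\begin{equation}\label{DZ}
 D_\mp\ln|Z_\pm|^2\le2-2\kappa-\tfrac43(\omega+m)+\tfrac23|Z_\mp|
 \qquad\text{if }|Z_\pm|\ge3 .
\end{equation}

Let $b(t)\ge1$ be a weight with $0\le\gamma:=b'/b\le1$, and define
\[
 M=\frac1\omega+b\chi=\frac{1+b\kappa}\omega,\qquad
 \xi=\frac{b\kappa}{1+b\kappa}\in[0,1).
\]
Then
\begin{equation}\label{xi}
 \omega=\frac1{(1-\xi)M},\qquad\kappa=\frac{\xi}{(1-\xi)b},\qquad
 (1-\xi)V=\frac1M+\frac\xi b .
\end{equation}

\begin{lemma}\label{key}
\begin{enumerate}
\item Where $|Z_+|\le3$ and $|Z_-|\le3$,
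\[
 \partial_t\ln M\le-2+\gamma+\frac1b+\frac1M .
\]
\item Where $|Z_\pm|\ge3$ and $\frac2b+\frac4{3M}\ge\frac{16}9$,
\[
 D_\mp\ln\big(|Z_\pm|^2M\big)\le-\frac29,
\]
whatever the value of $Z_\mp$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{Domega},
\[
 D_\pm\ln M=\xi(\gamma+2\Re A_\pm-6)-(1-\xi)(3+|A_\pm|^2+\Pi\mp F-V).
\]
Substituting $A_\pm=Z_\pm-1$ and using \eqref{xi}, we find
\begin{equation}\label{DM}
 D_\pm\ln M=2\Re Z_\pm-(1-\xi)|Z_\pm|^2-4
 -\Big(4-\gamma-\frac1b\Big)\xi+\frac1M-(1-\xi)(\Pi\mp F).
\end{equation}

(1) The function $\xi\mapsto\max_{0\le z\le3}\,(2z-(1-\xi)z^2)$ is
convex, and takes the values $1$ and $6$ at $\xi=0$ and $\xi=1$. It is
therefore at most $1+5\xi$. Average the two equations \eqref{DM}. The
terms in $F$ cancel and $\Pi\ge0$, so
\[
 \partial_t\ln M\le-3+\Big(1+\gamma+\frac1b\Big)\xi+\frac1M .
\]
Since $\xi<1$, the claim follows.

(2) Add \eqref{DZ} to the equation \eqref{DM} for $D_\mp$. By
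\eqref{signs}, the matter terms contribute at most $-\frac43m+m\le0$. The
term $-(4-\gamma-1/b)\xi$ is also nonpositive. The terms in $Z_\mp$ are
at most
\[
 \tfrac83|Z_\mp|-(1-\xi)|Z_\mp|^2\le\frac{16}{9(1-\xi)} .
\]
Using \eqref{xi} for $\omega$ and $\kappa$, we arrive at
\[
 D_\mp\ln\big(|Z_\pm|^2M\big)\le-2+\frac1{1-\xi}
 \Big(\frac{16}9-\frac{2\xi}b-\frac{1/3+\xi}M\Big).
\]
Now $\frac13+\xi\ge\frac43\xi$. By the hypothesis, the expression in
parentheses is at most $\frac{16}9(1-\xi)$. The right side is thus at
most $-2+\frac{16}9=-\frac29$.
\end{proof}

\begin{proposition}\label{chidecay}
We have $\chi\le Ce^{-t/15}$.
\end{proposition}

\begin{proof}
Let $s=(t-t_1)/15$, and put
\[
 b=\max\{1,e^s\},\qquad\overline M=\tfrac32\max\{e^{-s},\tfrac12\}.
\]
Choose $t_1\ge0$ so large that at $t=0$
\begin{equation}\label{Mregion}
 M\le\overline M,\qquad|Z_\pm|^2M\le9\overline M .
\end{equation}
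We claim that these inequalities persist. We have
$\overline M{}'/\overline M\ge-\frac1{15}$ at all times, and the
following bounds hold in the three stages.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c|c}
 &b&1/\overline M&-2+\gamma+1/b+1/\overline M&2/b+4/(3\overline M)\\\hline
 s\le0&1&\le\frac23&\le-\frac13&\ge2\\
 0\le s\le\ln2&\in[1,2]&\frac23b&\le-\frac1{10}&\ge\frac83\\
 s\ge\ln2&\ge2&\frac43&\le-\frac1{10}&\ge\frac{16}9
\end{array}
\]
Consider a state that satisfies \eqref{Mregion}. If $M=\overline M$, then
$|Z_\pm|\le3$, and part (1) of Lemma \ref{key} gives
\[
 \partial_t\ln(M/\overline M)\le-\tfrac1{10}+\tfrac1{15}<0 .
\]
If $|Z_\pm|^2M=9\overline M$, then $|Z_\pm|\ge3$, and part (2) gives
\[
 D_\mp\ln(|Z_\pm|^2M/\overline M)\le-\tfrac29+\tfrac1{15}<0 .
\]
Lemma \ref{barrier}, applied in each stage, proves the claim. In the last
stage, $\chi\le M/b\le\frac34e^{-s}$.
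\end{proof}

With the twist under control, the waves can be estimated much as in the
Gowdy case \cite{AR}.

\begin{proposition}\label{geom}
We have $|A_\pm|\le Ce^{-t}$, $\chi\le Ce^{-6t}$ and
$\omega^{-1}\le\frac13+Ce^{-3t}$.
\end{proposition}

\begin{proof}
By \eqref{odes},
\begin{equation}\label{mass}
 \partial_t\,\omega^{-1}=-(3+W+\Pi)\,\omega^{-1}+1+\chi
 \le-3\omega^{-1}+1+\chi .
\end{equation}
So $\omega^{-1}\le\frac13+Ce^{-t/15}$, and $\omega\ge\frac52$ from some
time $t_2$ on.

Suppose we know that $\omega\ge\underline\omega(t)$ and
$\chi\le\overline\chi(t)$, where $0<\underline\omega\le3$. At a state
with $|A_\pm|=\mathcal A\ge\max\{|A_\mp|,\overline\chi\}$, equation
\eqref{DA} gives
\begin{equation}\label{Abar}
 D_\mp|A_\pm|\le(2-\omega)\mathcal A+\omega\overline\chi
 \le(2-\underline\omega)\mathcal A+3\overline\chi .
\end{equation}
First take $\underline\omega=\frac52$, $\overline\chi=C_0e^{-t/15}$ and
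$\mathcal A=C_1e^{-t/15}$, with $C_1$ large. Lemma \ref{barrier}, applied
to $|A_\pm|^2-\mathcal A^2$, shows that $|A_\pm|\le\mathcal A$ for
$t\ge t_2$. Hence $P$ is bounded and $\chi\le Ce^{-6t}$. By \eqref{mass},
$\omega^{-1}\le\frac13+Ce^{-3t}$.

Now enlarge $t_2$, and take $\underline\omega=3-Ce^{-3t}$ and
$\overline\chi=Ce^{-6t}$. Let $\mathcal A$ solve
$\mathcal A'=(2-\underline\omega)\mathcal A+4\overline\chi$ with
$\mathcal A(t_2)$ large. Then
$\overline\chi\le\mathcal A\le C'e^{-t}$, and \eqref{Abar} gives
$|A_\pm|\le\mathcal A$ as before.
\end{proof}

\section{The Fluid}

To obtain a maximum principle for an arbitrary entropy solution, we use
exponential entropies. This idea is due to Lax \cite{Lax}; see \cite{LS}
for the classical isothermal gas. For $n>1/k$ let
\[
 \hat n=\sqrt{(n-a)(n-1/a)},\qquad\ell=\frac{an-1}{\hat n}\in(0,a),
\]
and define
\[
 \eta^\pm=e^{n\theta\pm\hat n\varphi}(\cosh\varphi\pm\ell\sinh\varphi),
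 \qquad
 q^\pm=e^{n\theta\pm\hat n\varphi}(\sinh\varphi\pm\ell\cosh\varphi).
\]

\begin{lemma}\label{convex}
The pairs $(\eta^\pm,q^\pm)$ are convex entropy pairs of \eqref{flat}.
\end{lemma}

\begin{proof}
By reflection it suffices to treat $(\eta,q)=(\eta^+,q^+)$. A Lorentz
boost translates $\varphi$. Up to a positive constant, it transforms
$(\eta,q)$ as a vector, while the conserved quantities and fluxes of
\eqref{flat} transform as a tensor. We may therefore compute at
$\varphi=0$.

There the identities $\ell\hat n=an-1$ and $\ell(n-a)=a\hat n$ give
\[
 (\partial_\theta\pm\partial_\varphi)q
 =\pm a(\partial_\theta\pm\partial_\varphi)\eta,
\]
so $(\eta,q)$ is an entropy pair. Write $U=(E,F)$ and $f(U)=(F,\Pi)$, and
consider the quadratic forms in $(d\theta,d\varphi)$
\[
 \mathcal Q^0=d^2\eta-\nabla_U\eta\cdot d^2U,\qquad
 \mathcal Q^1=d^2q-\nabla_U\eta\cdot d^2f .
\]
They equal $D^2\eta(dU,dU)$ and $D^2\eta(dU,Df\,dU)$ respectively, and
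$(\mathcal Q^0,\mathcal Q^1)$ transforms as a vector under boosts. At
$\varphi=0$, using $\hat n^2=n^2-n/k+1$ and $\hat n+\ell=n\ell/a$, we
find
\[
 \mathcal Q^0=n\Big(n-\frac1k\Big)e^{n\theta}
 \Big(d\theta^2+\frac{2\ell}a\,d\theta\,d\varphi+d\varphi^2\Big).
\]
This is positive definite. The matrix $Df$ is self-adjoint with respect
to $D^2\eta$ and has eigenvalues $\pm a$, so
$|\mathcal Q^1|\le a\mathcal Q^0$. Thus $(\mathcal Q^0,\mathcal Q^1)$ is
future timelike, and $\mathcal Q^0>0$ in every frame.
\end{proof}

\begin{proposition}\label{fluid}
Every entropy solution satisfies $\theta+|\varphi|\le C-\nu t$.
\end{proposition}

\begin{proof}
Let $\Sigma(t)$ be the essential supremum over $x$ of the right side of
\eqref{Sbound}. Fix $T$. In this proof $C_T$ and $O(1)$ depend on the
bounds for $w$ on $[0,T]$, but not on $n\ge2/k$.

Since $n-\hat n$ is bounded, we have $\eta^\pm_\theta=n\eta^\pm$ and
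$\eta^\pm_\varphi=(\pm n+O(1))\eta^\pm$. So \eqref{entropy} gives
\[
 \partial_t(\eta^\pm/c)+\partial_xq^\pm\le(nS_\pm+C_T)\,\eta^\pm/c .
\]
Where $\pm\varphi\ge0$, we have $S_\pm\le\Sigma$. Where $\pm\varphi<0$,
comparison with the value at $\varphi=0$ gives
$S_\pm\le\Sigma+C_T|\varphi|$. At such points
$\eta^\pm\le e^{-2\hat n|\varphi|}\eta^\mp$, and
$n|\varphi|e^{-2\hat n|\varphi|}$ is bounded. It follows that
$I_n=\int(\eta^++\eta^-)\,dx/c$ satisfies
\[
 I_n'\le(n\Sigma+C_T)I_n .
\]
As $n\to\infty$, $n^{-1}\ln I_n$ tends to $\esup_x(\theta+|\varphi|)$.
Hence
\[
 \esup_x(\theta+|\varphi|)(t)\le\esup_x(\theta+|\varphi|)(0)
 +\int_0^t\Sigma .
\]
By Proposition \ref{geom}, $\Sigma\le-\nu+Ce^{-2t}$, which completes the
proof.
\end{proof}

\section{Convergence to de Sitter Space}

\begin{proof}[Proof of Theorem \ref{T2}]
Proposition \ref{fluid} and \eqref{Ebound} give
$\mu e^{2|\varphi|}\le Ce^{-\beta t}$, and this is trivial in vacuum. So
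$W+\Pi\le Ce^{-2t}$. Since $\omega^{-1}$ is bounded, the identity in
\eqref{mass} gives
\[
 \partial_t\omega^{-1}\ge-3\omega^{-1}+1-Ce^{-2t},
\]
and so $\omega^{-1}\ge\frac13-Ce^{-2t}$. Together with Proposition
\ref{geom}, this proves \eqref{rates}.

(1) By \eqref{h}, $h=1+O(e^{-2t})$. In the orthonormal frame of
\eqref{metric}, the components of $N\,\mathrm{II}$ are
\[
 \begin{pmatrix}
 h&0&\pm\sqrt\kappa\\
 0&1+\frac12P_t&\frac12e^PQ_t\\
 \pm\sqrt\kappa&\frac12e^PQ_t&1-\frac12P_t
 \end{pmatrix}.
\]
This matrix is the identity up to $O(e^{-t})$, and
$N^{-1}=H+O(e^{-2t})$. The bound on $\mathrm{II}$ follows. The remaining
connection coefficients are multiples of $(J-F)/N$ and of the real and
imaginary parts of $(A_+-A_-)/N$, so they are $O(e^{-t})$.

The time derivatives of $\ln(e^{-t}B)$, $P$ and $Q$ are $O(e^{-t})$, and
by \eqref{twist} so are those of $G^1$ and $G^2$. Hence
$e^{-t}B,P,Q,G^j$ converge uniformly, at that rate, to bounded functions
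$B_\infty,P_\infty,Q_\infty,G^j_\infty$, with $\inf B_\infty>0$. This
proves (1).

(2) The coefficient $c=N/B$ is comparable to $e^{-t}$. By
\eqref{constraints}, $P_x$ and $Q_x$ are bounded, so $P_\infty$ and
$Q_\infty$ are Lipschitz. By (1), the coordinate speed of any causal
curve is at most $Ce^{-t}$. A future inextendible causal curve therefore
reaches $t=\infty$ and has a spatial limit $(x_*,y_*)$. At time $t$, its
causal past lies within $Ce^{-t}$ of that point. Near it, put
\[
 \hat x=\int_{x_*}^xB_\infty\,dx',\qquad
 \hat y^j=y^j-y^j_*+\int_{x_*}^xG^j_\infty\,dx' .
\]
In these coordinates the limit of $e^{-2t}\bar g$ is
\[
 d\hat x^2+e^{P_\infty}(d\hat y^1+Q_\infty d\hat y^2)^2
 +e^{-P_\infty}(d\hat y^2)^2 .
\]
A constant linear change of $\hat y$ makes this Euclidean at $x_*$, and
thus Euclidean up to $O(e^{-t})$ on the causal past. Since
$N^2=H^{-2}+O(e^{-2t})$, assertion (2) follows.

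(3) Consider a future directed causal geodesic with affine parameter
$\tau$ and energy $\mathcal E=N\,dt/d\tau$. Let $\bar X$ be the spatial
part of its tangent, and $X^1$ the orthonormal component along
$\partial_x$. The geodesic equation gives
\[
 \frac{d\mathcal E}{dt}=-\tfrac12(J-F)X^1
 -\frac N{\mathcal E}\,\mathrm{II}(\bar X,\bar X)\le Ce^{-2t}\mathcal E
\]
for large $t$, because $\mathrm{II}$ is then positive and
$|X^1|\le\mathcal E$. So $\mathcal E$ is bounded, and
$\tau=\int N\,dt/\mathcal E$ tends to infinity.
\end{proof}

\section{Radiation}

\begin{proof}[Proof of Theorem \ref{T3}]
For $a^2=1/3$ we have $(3a\pm v)/(1\pm av)=3a=4k=\nu$. The one term of
\eqref{S} that does not decay is therefore a constant. It translates all
states equally, which does not affect $d_0$.

Let $\mathcal K(t)$ be the convex set of states $w$ with
\[
 |A_\pm|\le e^{-t/2},\quad|\omega-3|\le e^{-t/2},\quad
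 \chi\le e^{-t},\quad\theta+|\varphi|\le-kt .
\]
It is preserved by steps (1) and (2) of the scheme. On it,
$\mu e^{2|\varphi|}\le e^{-t}$ by \eqref{Ebound}. On the respective faces
of $\mathcal K(t)$, the system \eqref{ODE} gives
\begin{gather*}
 \tfrac d{dt}|A_\pm|\le-e^{-t/2}+O(e^{-t}),\qquad
 \tfrac d{dt}|\omega-3|\le-3e^{-t/2}+O(e^{-t}),\\
 \dot\chi=(-6+O(e^{-t/2}))\chi,\qquad S_\pm=-4k+O(e^{-t/2}).
\end{gather*}
So for large $t$ step (3) preserves the family $\mathcal K(t)$ as well.
By Theorem \ref{T2} and Proposition \ref{fluid}, the solution of Theorem
\ref{T1} lies in $\mathcal K(t_*)$ for all large $t_*$. Fix such a time,
and continue the solution from $t_*$ by the scheme.

Let $d_*$ and $\mathcal V_*$ be $d$ and $\mathcal V$ with the term in
$\ln c$ omitted; note that $\mathcal R$ does not depend on $c$. For two
solutions of \eqref{ODE} in $\mathcal K(t)$, integrate the derivative of
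$\mathcal R$ along the segment that joins them. Up to errors
$O(e^{-t/2})\,d_*$, and using $|\lambda_\pm+2k|<2$ and Proposition
\ref{triangle}, we obtain
\begin{align*}
 \tfrac d{dt}d_0&\le3|\Delta\ln\omega|,&
 \tfrac d{dt}|\Delta\ln\omega|&\le-3|\Delta\ln\omega|,\\
 \tfrac d{dt}|\Delta A_\pm|&\le-2|\Delta A_\pm|+|\Delta A_\mp|,&
 \tfrac d{dt}|\Delta P|&\le|\Delta A_+|+|\Delta A_-| .
\end{align*}
The right sides sum to zero, so $\frac d{dt}d_*\le Ce^{-t/2}d_*$. Steps
(1) and (2) do not increase $\mathcal V_*$, and $\mathcal V_*$ is lower
semicontinuous as the mesh is refined. Hence $\mathcal V_*$ is bounded
for all $t\ge t_*$. Since $\ln\rho=\theta/k-\ln\omega+\ln\Lambda$, this
proves the variation bounds.

On $\mathcal K(t)$ we have $\dot c/c\le-1+e^{-t/2}$. So on the unit
interval beginning at time $t$ the mesh ratio $\Delta x/\Delta t$ is
$O(e^{-t})$. Also $\dot\theta+4k$ and $\dot\varphi$ are $O(e^{-t/2})$ in
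step (3). As in Proposition \ref{BV}, the pair $(\theta+4kt,\varphi)$
changes by $O(e^{-t/2})$ in $L^1$ over that interval. It therefore
converges in $L^1$, and its limit has bounded variation. Since
$\omega\to3$ uniformly, the theorem follows.
\end{proof}

\end{document}
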